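# Weighted vertex-connectivity augmentation below factor two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a $(3/2+\varepsilon)$-approximation for making a connected graph 2-vertex-connected, and for making a 2-vertex-connected graph 3-vertex-connected, by adding links of minimum total cost. The best previous ratio for both problems was 2, dating from 1981 and 1999 respectively. For every fixed $k$, we also give a 2-approximation for raising vertex connectivity from $k$ to $k+1$.

## 1. Introduction

In **$k$-VCA** we are given a $k$-vertex-connected graph $G=(V,E)$ on $n\ge k+2$ vertices and a set $L$ of additional edges, called *links*, with rational costs $c\ge0$. We seek a cheapest $J\subseteq L$ such that $G+J$ is $(k+1)$-vertex-connected. We assume that a solution exists and that $G+L$ is simple.

**Previous results.**

| Case | Best previous ratio | This paper |
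|---|---|---|
| $k=1$ | 2 (Frederickson–JáJá [9]; see also [15]) | $3/2+\varepsilon$ |
| $k=1$, unit costs | 1.8596 (Hyatt-Denesik–Jabal Ameli–Sanità [14], after [17, 1]) | $3/2+\varepsilon$ |
| $k=2$ | 2 (Auletta–Dinitz–Nutov–Parente [2]) | $3/2+\varepsilon$ |
| $k=2$, unit costs, $G$ a cycle | 1.8704 (Gálvez–Sanhueza-Matamala–Soto [11]) | $3/2+\varepsilon$ |
| $k=3,4$ | 3 (Dinitz–Nutov [7]) | 2 |
| fixed $k\ge5$ | 4 (Nutov [16], for $n\ge 3k-5$) | 2 |

When $k$ is part of the input, Belgi and Nutov [3] recently obtained ratio $17/3$.

**Theorem 1.** For $k\in\{1,2\}$ and every fixed $\varepsilon>0$, $k$-VCA has a deterministic polynomial-time $(3/2+\varepsilon)$-approximation.

**Theorem 2.** For every $k\ge 1$, $k$-VCA has a deterministic 2-approximation running in time $n^{O(k^3)}$ times a polynomial in the input size.

Theorem 1 matches the best known ratio for weighted *edge*-connectivity augmentation, due to Traub and Zenklusen [19] (see [5] for recent progress on trees). That problem is a special case of 2-VCA. Indeed, it reduces to augmenting a ring $x_1,\dots,x_n$ [10], and the ring can be replaced by a cycle $v_1,\dots,v_n$ with each $x_i$ adjacent to $v_{i-1}$ and $v_i$.

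**Method and credit.** We follow the strategy of Hathcock and Zlatin [12] for Steiner edge-connectivity augmentation. They complete the instance with auxiliary links that do not change the optimum, and treat bounded connected groups of links as hyper-links. They then improve a structured directed solution by exchanging thin collections of hyper-links. Their work builds on Traub and Zenklusen [18, 19], from whom we take festoons, the cutting of a dependency forest, and the local-search potential.

The main obstacle for vertex connectivity is that one minimum cut can leave arbitrarily many components. An optimal solution may join these by a long path, and dynamic programming cannot remember which components the path has visited. We complete the instance with *bottleneck links* between the components (Lemma 6). These let us split the optimum into bounded groups at negligible cost (Lemma 11), a role played in [12] by the Borchers–Du theorem [4]. A separate rooting lemma (Lemma 4) is used for both theorems.

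## 2. Rooting, and the proof of Theorem 2

For $X\subseteq V$, let $N(X)$ be its set of neighbours outside $X$. Put $X^+=X\cup N(X)$ and $X^*=V\setminus X^+$. Call $X$ *tight* if $X,X^*\neq\emptyset$ and $|N(X)|=k$. Then $X^*$ is also tight, and $X^{**}=X$. A link *covers* $X$ if it joins $X$ to $X^*$. A link set is feasible exactly when it covers all tight sets.

**Lemma 3 (uncrossing).** Let $X,Y$ be tight, with $X\cap Y\ne\emptyset$ and $X^*\cap Y^*\neq\emptyset$. Then $X\cap Y$ and $X\cup Y$ are tight, and $(X\cap Y)^+=X^+\cap Y^+$.

*Proof.* We have $(X\cup Y)^+=X^+\cup Y^+$ and $(X\cap Y)^+\subseteq X^+\cap Y^+$. Hence $|N(X\cap Y)|+|N(X\cup Y)|\le2k$. Both terms are at least $k$, so equality holds throughout. ∎

Call a set of $k+1$ vertices *inseparable* if no set of at most $k$ vertices separates two of them.

**Lemma 4.** Every feasible $J^*$ contains a set $J$ of at most $k(k+1)(2k+1)$ links such that $G+J$ has an inseparable set.

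*Proof.* Fix distinct vertices $s,t$. Let $\mathcal A$ be the family of tight sets $X$ with $t\in X^*$, and let $\mathcal L$ consist of its members that contain $s$. By Lemma 3, intersecting members of $\mathcal A$ have their union and intersection in $\mathcal A$. Suppose $\mathcal L\neq\emptyset$.

While some member of $\mathcal L$ avoids $a_1,\dots,a_{i-1}$, let $M_i$ be the largest such member. Choose $a_ib_i\in J^*$ with $a_i\in M_i$ and $b_i\in M_i^*$. The sets $M_i$ decrease. Every member of $\mathcal L$ contains some $a_j$, and it lies in $M_j$ for the first such $j$.

If some $X\in\mathcal A$ has $a_i\in X$ and $b_i\in X^+$, Lemma 3 gives a smallest such set $D_i$. Let $\pi(i)$ be the first $j$ with $a_j\in D_i\cup M_i$. Since $D_i\not\subseteq M_i$, we get $\pi(i)<i$ and $a_{\pi(i)}\in D_i\subseteq M_{\pi(i)}$.

Start at an index $i$ with $a_i$ in the smallest member of $\mathcal L$, and apply $\pi$ as long as it is defined. Rename the links $a_ib_i$ and sets $M_i$ encountered as $u_1v_1,\dots,u_mv_m$ and $B_1\subset\dots\subset B_m$. Then:

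- $u_i\in B_i$, and $u_j\notin B_i$ for $j>i$;
- $v_i\in B_{i+1}^+$ for $i<m$;
- if $Y\in\mathcal A$ contains $u_i$ and is not covered by $u_iv_i$, then $i<m$ and $u_{i+1}\in Y$.

In particular, these $m$ links cover $\mathcal L$. Applying the last property to $Y=X\cap B_j$, with Lemma 3, gives:

$(*)$ If a tight set $X$ contains $u_i$, is not covered by $u_iv_i$, and has $X^*\cap B_j^*\ne\emptyset$ for some $j>i$, then $u_{i+1}\in X$.

Suppose $m\ge4k+3$. We claim that $J=\{u_iv_i:i\le2k+1\}$ makes $\{u_1,\dots,u_{k+1}\}$ inseparable. Otherwise this set meets both $X$ and $X^*$ for some tight $X$ not covered by $J$.

One of the $2k+1$ vertices $u_{2k+3},\dots,u_{4k+3}$ avoids $N(X)\cup N(B_{2k+2})$. It lies in $B_{2k+2}^*$ and, by symmetry, we may assume it lies in $X^*$. By $(*)$, $X$ contains $u_{k+1},\dots,u_{2k+2}$. One of the last $k+1$ of these lies in $B_{k+1}^*$. Now $(*)$ applied to $X^*$ gives $u_{k+1}\in X^*$, a contradiction.

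In the remaining case, for every pair $s,t$, at most $4k+2$ links of $J^*$ cover $\mathcal L$. Take any $k+1$ vertices and unite these links over their $\binom{k+1}2$ pairs. ∎

Both algorithms try all sets $J$ of this size. Whenever $G+J$ has an inseparable set $\Gamma$, they add $J$ to $G$ and solve the remaining instance. They return the cheapest result. We may therefore assume that **$G$ has an inseparable set $\Gamma$**.

Call a tight set disjoint from $\Gamma$ a *demand*. Covering all demands suffices for feasibility, because every $k$-cut of the augmented graph leaves a component disjoint from $\Gamma$.

*Proof of Theorem 2.* Replace every edge and link by two opposite arcs, of cost zero for edges and of the link's cost for links. Add a root with zero-cost arcs to $\Gamma$. Frank and Tardos [8] compute in polynomial time a cheapest subdigraph with $k+1$ internally disjoint paths from the root to every vertex.

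By Menger's theorem, the bidirected optimum is such a subdigraph, so the cost is at most $2\,\mathrm{OPT}$. The underlying links cover every demand $X$, since otherwise $N(X)$ would separate $X$ from the root. ∎

## 3. The completed instance

We turn to Theorem 1. Adding a vertex adjacent to all others reduces $k=1$ to $k=2$, so let $k=2$. Add all zero-cost links to $G$ and delete links that cover no tight set. The ends of a remaining link are nonadjacent and are not joined by three internally disjoint paths in $G$. We may assume that a demand exists.

### The SPQR tree

We use the following standard facts [20, 13, 6]. A simple 2-connected graph has an SPQR tree, computable in polynomial time. Each node has a *skeleton*, which is a cycle (S), at least three parallel edges (P), or a simple 3-connected graph (R). No two S-nodes and no two P-nodes are adjacent. Each skeleton edge is either an edge of $G$ or is *shared* with an adjacent node. Gluing along the shared edges and deleting them gives $G$.

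The 2-cuts of $G$ are:

- the two vertices of a P-node, leaving one component per shared edge;
- the ends of any other shared edge, leaving two components;
- two nonadjacent vertices of an S-skeleton, leaving two components.

Orient each tree edge towards the side containing $\Gamma$. A sink contains $\Gamma$ in its skeleton, so it is an R-node or a triangle. Root the tree there. The *poles* of a nonroot node are the ends of the edge shared with its parent.

We define lists, called *blocks*, from the leaves upwards. The block $W(e)$ of an edge $e\in E$ is $e$ itself. The block of an edge shared with a child $\mu$ is the following list $W_\mu$.

- If $\mu$ is an R-node, list its non-pole vertices and the blocks of its non-parent edges, in any order.
- If $\mu$ is an S-node, let $v_0e_1v_1\dots e_mv_m$ be its skeleton without the parent edge. Put $W_{ij}=W(e_{i+1}),v_{i+1},\dots,v_{j-1},W(e_j)$ and $W_\mu=W_{0m}$.
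- If $\mu$ is a P-node, each child $\nu$ gives a *petal*, consisting of $W_\nu$ followed by a new element, its *marker*. List the petals, followed by the edge of $G$ between the poles if the skeleton has one. The union of the petals is a *flower*.

Treat the root as an R-node without poles. Its list is a linear order on the set $\Omega$ of all vertices, edges and markers.

Let $\mathcal F$ consist of the following sets at nonroot nodes:

- $W_\mu$, at an R-node;
- $W_{ij}$ with $j\ge i+2$, at an S-node;
- every nonempty union of petals, at a P-node.

By the description of 2-cuts, the sets $X\cap V$ with $X\in\mathcal F$ are exactly the demands. Write $X^+$ for $(X\cap V)^+$. Each member of $\mathcal F$ contains all edges incident with its vertices. Call a union of at least two petals of one flower *compound*.

Two sets *overlap* if they intersect and neither contains the other. A member at a node contains or avoids each child block. Hence **overlapping members belong to the same S-node or the same P-node**.

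### Spans and virtual links

The *span* $S_\ell$ of a link $\ell$ is the smallest $X\in\mathcal F$ such that $X^+$ contains both ends. If there is no such $X$, put $S_\ell=\Omega$.

To see that a smallest one exists, suppose $X$ and $Y$ both qualify. If they were disjoint, no edge would join them. Then both ends would be neighbours of both sets, and deleting the ends would leave at least three components. This gives three internally disjoint paths between the ends, which is excluded.

If $X$ and $Y$ overlap, then $X\cap Y$ qualifies unless it is a single block $W(e)$ of an S-node. In that case $e$ is shared, since the ends of $\ell$ are nonadjacent, and the largest member at that child qualifies. So some qualifying member always lies in $X\cap Y$.

Consequently,
$$\ell\text{ covers }X\iff X\text{ contains an end of }\ell\text{ and }S_\ell\not\subseteq X.\tag{1}$$

A link has compound span exactly when its ends lie in two different petals of one flower. Its span is then the union of these two petals. We call it a *petal link* and view it as an edge between the two petals.

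For any two petals joined by a path of petal links, add a **virtual link**. Its ends are their markers and its span is their union. Its cost is the minimum, over such paths, of the largest cost on the path. Virtual links also count as petal links, and (1) defines what they cover. The original links are called *real*.

**Lemma 5.** The following hold, for real and virtual links.

- **(F1)** The union of two intersecting members of $\mathcal F$ is a member. A vertex or marker $h$ that lies in a member lies in a smallest member $C_h$, which is not compound.
- **(F2)** Flowers and noncompound members are intervals of $\Omega$. A member meeting a flower $I$ lies in one petal, is a union of petals of $I$, or contains $I$.
- **(F3)** A member containing an end of $\ell$ meets $S_\ell$. A member overlapping $S_\ell$ contains an end of $\ell$.
- **(F4)** If a member $X$ overlaps $C_h$, then $h\notin X$, and both $X$ and $X\cup\{h\}$ are intervals.

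*Proof.* (F1) and (F2) follow from the construction and the description of overlaps.

For (F3), an end of $\ell$ either lies in $S_\ell$ or is incident with an edge in $S_\ell$. This gives the first statement. The second is clear for petal links. Otherwise, by symmetry, let $S_\ell=W_{ij}$ overlap $X=W_{i'j'}$ with $i<i'<j<j'$. If $X$ contains no end, both ends lie in $W_{ii'}\cup\{v_i,v_{i'}\}$. Then the ends are adjacent or the span is smaller, a contradiction.

For (F4), $C_h$ and $X$ belong to one S-node. By minimality, $h$ is a skeleton vertex $v_p$ and $C_h=W_{p-1,p+1}$. So $X$ has the form $W_{ip}$ or $W_{pj}$. ∎

**Lemma 6.** A cover of $\mathcal F$ by real and virtual links can be converted in polynomial time into a cover by real links of no greater cost.

*Proof.* Fix a flower $I$. Its virtual links cover only unions of its petals. By (F2) and (F3), a link covering such a union is a petal link of $I$ or covers $I$.

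Form a graph on the petals and one extra node. Each petal link of $I$ in the cover joins its two petals. Each link of the cover that covers $I$ joins the petal containing its end to the extra node. All unions of petals of $I$ are covered exactly when this graph is connected.

Delete a virtual link. If the graph becomes disconnected, some real link on the path defining its cost reconnects it, and that link costs no more. Repeat. ∎

## 4. The local search

An *arc* is a link $\ell$ with a chosen end $h$, its *head*. It covers $X$ if $h\in X$ and $S_\ell\not\subseteq X$.

From any set of arcs covering $\mathcal F$ we extract an *ordered solution* $f_1,\dots,f_m$, with heads $h_1,\dots,h_m$. While some member avoids $h_1,\dots,h_{i-1}$, take a maximal such member $A_i$ and let $f_i$ be an arc covering it. This takes polynomial time, and $m\le|\Omega|$.

Define the *rank* of $X\in\mathcal F$ by $r(X)=\min\{i:h_i\in X\}$, and put $r(\Omega)=0$. If $r(X)=i$, then $X\subseteq A_i$ by (F1) and maximality. Therefore
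$$f_{r(X)}\text{ covers }X.\tag2$$

For links, write $\ell\to\ell'$ if $S_\ell$ contains an end of $\ell'$. For an index $i$, write $i\to\ell'$ if $C_{h_i}$ contains an end of $\ell'$.

A **move** is a rooted tree whose nodes are a multiset $Z$ of links and a set $D$ of indices, such that:

- the root is a link $\ell_0$ with $r(S_{\ell_0})<i$ for all $i\in D$;
- every other node $x$ has as its parent a link $s(x)$, its *support*, with $x\to s(x)$.

**Lemma 7.** Deleting the arcs $f_i$ with $i\in D$, and adding both arcs of every link in $Z$, preserves coverage of $\mathcal F$.

*Proof.* By (2), only sets $X$ with $r(X)=i\in D$ matter. Suppose $Z$ does not cover $X$. Since $X\supseteq C_{h_i}$, it contains an end of $s(i)$, and hence its span by (1). Continuing up the tree gives $S_{\ell_0}\subseteq X$. This contradicts $r(S_{\ell_0})<i$. ∎

For a set $W$ of nodes, let $\partial W$ be the set of supports $s(x)$ such that exactly one of $x$ and $s(x)$ lies in $W$. A move is **$\alpha$-thin** if its node set can be split recursively in two, down to singletons, so that:

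- every set $W$ that occurs has $|\partial W|\le\alpha$;
- at each split, the heads of the indices on the two sides lie in disjoint intervals of $\Omega$.

Given weights $w_i\ge0$, the *gain* of a move is $w(D)-\frac32c(Z)$. Put $n_0=5|L|+|\Omega|$, where $L$ is the set of real links.

**Lemma 8.** For fixed $\alpha$, one can find in polynomial time a (possibly empty) move whose gain is at least that of every $\alpha$-thin move with at most $n_0$ nodes.

*Proof.* Try every root $\ell_0$. A *token* is a pair $(\ell,d)$ with $0\le d\le n_0$, and it costs $c(\ell)$. It supports a token $(\ell',d+1)$ if $\ell'\to\ell$. It supports an index $i>r(S_{\ell_0})$ if $i\to\ell$.

A *state* $(U,A,B)$ consists of a possibly empty interval $U$ and two sets of at most $\alpha$ tokens. A *plan* for this state is a token set $T\supseteq B$ and a set $D$ of indices with heads in $U$. Every element of $T\cup D$ other than $(\ell_0,0)$ must be supported by a token in $T\cup A$. The value of the plan is $w(D)-\frac32c(T)$.

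Initially, store for each state a best plan with at most one element, if one exists. Then perform $n_0$ rounds. In each round, consider all triples of states such that $U_1,U_2$ are disjoint subsets of $U$ and
$$B\subseteq B_1\cup B_2,\qquad A_1\cup A_2\subseteq A\cup B_1\cup B_2.$$
The union of the plans stored for $(U_1,A_1,B_1)$ and $(U_2,A_2,B_2)$ is a plan for $(U,A,B)$. Their indices are disjoint, so its value is at least the sum of their values. Store it if it is an improvement.

Every plan for a state $(U,\emptyset,\emptyset)$ gives a move, since following supports decreases $d$ and must end at $(\ell_0,0)$. Return the best one.

Now take a thin move and label each link by its depth. To each set $W$ in its splitting, assign the state $(U,\partial W\setminus W,\partial W\cap W)$, where $U$ is the smallest interval containing its heads. Every split satisfies the conditions above. By induction, after $|W|-1$ rounds the stored value is at least the value of $W$. ∎

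Sections 5 and 6 prove the following.

**Theorem 9 (decomposition).** For every integer $q\ge2$ there is $\alpha(q)$ with this property. For every ordered solution and all weights $w\ge0$, there are $\alpha(q)$-thin moves $(Z_j,D_j)$, each with at most $n_0$ nodes, such that the $D_j$ are disjoint and nonempty and
$$\sum_jc(Z_j)\le(1+7/q)\,\mathrm{OPT},\qquad\sum_jw(D_j)\ge(1-3/q)\sum_iw_i.$$

*Proof of Theorem 1.* Assume $\varepsilon\le1/2$ and put $q=\lceil22/\varepsilon\rceil$. Start with an ordered solution extracted from all real arcs.

Let $C$ be the cost of the links underlying the current solution. A link $\ell$ contributes $c(\ell)$ to the *potential* if one of its arcs is used, and $\frac32c(\ell)$ if both are used. Divide $c(\ell)$ equally among its used arcs to define $w$. Then $\sum_iw_i=C$.

Deleting arcs lowers the potential by at least their weight. Adding both arcs of $\ell$ raises it by at most $\frac32c(\ell)$. So applying a move and extracting a new ordered solution lowers the potential by at least the gain.

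Do this as long as Lemma 8 finds a move of gain at least $C/(q|\Omega|)$. Each step multiplies the potential by at most $1-2/(3q|\Omega|)$. The potential stays between the smallest link cost and $\frac32c(L)$, so there are polynomially many steps.

If $C>(3/2+\varepsilon)\mathrm{OPT}$, the at most $|\Omega|$ moves of Theorem 9 have total gain at least
$$(1-3/q)C-\tfrac32(1+7/q)\mathrm{OPT}\ \ge\ (\varepsilon/2-10/q)\,C\ \ge\ C/q,$$
so the algorithm does not stop. At termination, Lemma 6 therefore gives a real solution of cost at most $(3/2+\varepsilon)\mathrm{OPT}$. ∎

## 5. Splitting a connected set of petal links

Let $K$ be a connected set of real petal links of one flower. Order the petals it touches linearly. Let $P_0$ be the earliest, and let $P_*$ be any one of them, called the *anchor*.

**Lemma 10.** One can add at most $4|K|$ virtual links between these petals, of total cost at most $7c(K)/q$, and partition all the links into connected *groups* of size bounded in terms of $q$, such that:

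- every $P\ne P_0$ is touched by a group $G_P$ that also touches an earlier petal;
- some group $G_0$ touches $P_0$ and $P_*$.

Several copies of a virtual link are allowed.

*Proof.* Take a spanning tree $T$ of $K$, and make each link of $K\setminus T$ a group by itself. Put $\beta(e)=\lfloor\log_qc(e)\rfloor$. Choose a residue $\rho$ modulo $q$ such that the links of $T$ with $\beta\equiv\rho$ cost at most $c(T)/q$ in total.

For $t\equiv\rho$, *band $t$* consists of the links of $T$ with $t\le\beta<t+q$. Let $\mathrm{rep}_t(P)$ be the earliest petal reachable from $P$ by links of $T$ with $\beta<t$.

For each link of band $t$, add virtual *connectors* from its two petals to their representatives, omitting loops. Each connector costs less than $q^t$. View the link with its connectors as one edge between the representatives. These edges form a forest.

Let $\Theta$ be a tree of this forest, let $P_\Theta$ be its earliest node, and put $M=q^{q+1}$. If $\Theta$ has fewer than $M$ edges, make it one group. Otherwise split it into edge-disjoint subtrees with between $M$ and $3M$ edges. To do so, root it. While more than $3M$ edges remain, take a lowest node with at least $M$ edges below it, and remove branches there totalling between $M$ and $2M$ edges.

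Make each subtree a group, adding a virtual link to $P_\Theta$ if it does not already touch $P_\Theta$. This link costs less than $q^{t+q}$, while the real links of the group cost at least $q^{t+q+1}$. These additions cost at most $c(T)/q$ in total.

For $P\neq P_0$, take the largest $t\equiv\rho$ with $\mathrm{rep}_t(P)=P$. Then $P$ is a node of a tree $\Theta$ in band $t$, and $P_\Theta=\mathrm{rep}_{t+q}(P)$ is earlier than $P$. Any group of $\Theta$ touching $P$ serves as $G_P$.

If $P_*=P_0$, any group touching it serves as $G_0$. Otherwise take the largest $t\equiv\rho$ with $\mathrm{rep}_t(P_*)\ne P_0$. Some group of band $t$ touches $\mathrm{rep}_t(P_*)$ and $P_0$. Add to it a connector from $P_*$ to $\mathrm{rep}_t(P_*)$ if these differ.

Each link $e$ of band $t$ pays for at most three connectors. They cost at most $3c(e)$ if $\beta(e)=t$, and at most $3c(e)/q$ otherwise. So all connectors cost at most $6c(T)/q$. ∎

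Suppose now that some petals $P$ have a designated incident link $\varphi(P)\in K$ and a nonnegative weight.

**Lemma 11.** The groups can be merged into connected *parts* of at most $b=b(q)$ links such that:

- **(a)** one part, the *main part*, touches $P_0$ and $P_*$, and contains $\varphi(P_0)$ if this is defined;
- **(b)** for each $P\neq P_0$ with a designated link, the part containing $\varphi(P)$ touches a petal earlier than $P$, except for petals having at most a $1/q$ fraction of the total weight.

*Proof.* Suppose $P\neq P_0$ is the earliest petal touched by the group containing $\varphi(P)$. Draw an arrow from that group to $G_P$, with the weight of $P$.

Each group has at most one outgoing arrow, and the earliest petal strictly decreases along arrows. So the arrows form a rooted forest. Its in-degrees are bounded in terms of $q$, because a group touches boundedly many petals.

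Delete the arrows at depths in the lightest residue class modulo $q$, and merge each remaining tree. These trees have bounded depth and degree, and (b) holds. Finally merge the parts containing $G_0$ and $\varphi(P_0)$, both of which touch $P_0$. ∎

We may assume $b\ge4$.

## 6. Proof of the decomposition theorem

Fix an optimal set $J^*$ of real links.

### 6.1 Pieces

A *bundle* is a connected component of the petal links of $J^*$ at one flower.

All other links of $J^*$ have intervals as spans. A *festoon* is a sequence of such links whose spans have strictly increasing left and right endpoints, with two spans intersecting exactly when they are consecutive. Partition these links by repeatedly removing a festoon whose union of spans is inclusion-maximal.

Bundles and the chosen festoons are called *pieces*. For a piece $\Phi$, put $S(\Phi)=\bigcup_{\ell\in\Phi}S_\ell$, which lies in $\mathcal F\cup\{\Omega\}$ by (F1). Put $r(\Phi)=r(S(\Phi))$.

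**The spans of pieces form a laminar family.** Suppose the spans of two festoons overlap. From their links take a minimal subfamily of intervals with the same union and a connected intersection graph. This is a festoon, which contradicts the maximality of the one chosen first. A festoon's span is not compound, since by (F2) a festoon inside a flower lies in one petal. Bundles of one flower have disjoint spans, and (F2) excludes all other overlaps.

Every piece is strongly connected under $\to$. For festoons this follows from (F3). For any connected set of petal links it holds because links sharing a petal point to each other. For $X\in\mathcal F$ we obtain:

- **(H1)** If $X$ contains an end or the span of a link of $\Phi$, and $S(\Phi)\not\subseteq X$, then $\Phi$ covers $X$.
- **(H2)** If $X$ overlaps $S(\Phi)$, then $\Phi$ covers $X$.
- **(H3)** If $\Phi$ covers $X$, then $S(\Phi)$ meets $X$ and is not contained in it.

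For (H1), if $\Phi$ did not cover $X$, its links with span inside $X$ would form a nonempty proper subset closed under $\to$. For (H2), $X$ contains or overlaps some $S_\ell$, so (F3) and (H1) apply. (H3) follows from (F3).

### 6.2 Routes and clusters

Give each piece $\Phi$ with $S(\Phi)\ne\Omega$ a *parent*, chosen among the pieces covering $S(\Phi)$:

- if some have rank less than $r(\Phi)$, choose among those one of largest rank;
- otherwise choose one with largest span.

By (H3) and laminarity, the parent's span strictly contains $S(\Phi)$. We obtain a forest in which ranks never increase upwards and roots have rank 0.

For each index $i$, let $\sigma(i)$ be a piece covering $C_{h_i}$ whose span has maximum size. The *route* of $i$ goes upwards from $\sigma(i)$ and ends at the first piece of rank less than $i$. A piece is *active* if it is a nonfinal piece of some route.

**Every span on route $i$, except possibly the first, contains $h_i$.** Indeed, a later span meets $C_{h_i}$ and is not contained in it. It cannot overlap $C_{h_i}$, by (H2) and the choice of $\sigma(i)$.

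If $h_i\notin S(\sigma(i))$, call this start *exceptional*. Its span overlaps $C_{h_i}$, so it is a festoon, and $S(\sigma(i))\cup\{h_i\}$ is an interval by (F4). All other nonfinal pieces of route $i$ have rank exactly $i$.

Suppose an exceptional nonfinal start $\sigma(i)$ has rank $g$. Then $g>i$, and $h_i$ is the nearest of $h_1,\dots,h_{g-1}$ to the left or to the right of $h_g$. Hence:

$(**)$ Apart from at most two pieces, all active pieces of rank $g$ lie on route $g$.

Call a forest edge *strict* if the rank drops along it. Label each strict edge by the number of strict edges above it, modulo $q$. A route has at most two strict edges. So for some label, the indices whose routes use that label have at most a $2/q$ fraction of the weight.

Discard these indices. Delete the edges with that label, and the parent edges of inactive pieces. Call the remaining trees *clusters*. Each surviving route lies in one cluster. An upward path in a cluster has at most $q$ different ranks.

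The *region* of a festoon is its span, and the region of a bundle is its flower. By (F2) and laminarity, the regions form a laminar family of intervals, and no region overlaps the span of a piece. Also, a region containing $S(\Phi)$ contains the region of $\Phi$.

**Lemma 12.** For every region $Y$, a cluster has at most three pieces with span $Y$ and at most $4q+1$ pieces covering $Y$.

*Proof.* If the cluster's root has span $Y$, no other piece of the cluster does. Otherwise the first bound follows from $(**)$, since spans increase strictly along a route.

The pieces covering $Y$ have spans strictly containing $Y$, so these spans are nested. Let $\Phi$ be such a piece of the cluster with smallest span. Let $\Psi$ be another, with $r(\Psi)<r(\Phi)$.

On the path from $\Phi$ to the cluster's root, let $\Phi'$ be the last piece of rank greater than $r(\Psi)$. It is not the root. The piece $\Psi$ has an end in $Y\subseteq S(\Phi')$, so it covers $S(\Phi')$ by (H1). By the parent rule, the parent of $\Phi'$ has rank at least $r(\Psi)$, and hence exactly $r(\Psi)$. Thus every rank of a covering piece occurs on this one path, and there are at most $q$ such ranks.

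Suppose three covering pieces $\Psi_1,\Psi_2,\Psi_3$ of rank $g$ occur in this order on route $g$. The parent of $\Psi_1$ has rank $g$, so it was chosen with largest span. But its span lies in $S(\Psi_2)\subsetneq S(\Psi_3)$, and $\Psi_3$ covers $S(\Psi_1)$ by (H1). This is a contradiction.

By $(**)$, each rank therefore contributes at most four active covering pieces. The root contributes at most one more. ∎

### 6.3 Constructing the moves

For each remaining edge from $\Phi$ to its parent, fix a link $y(\Phi)$ of the parent that covers $S(\Phi)$. Then
$$S_{y(\Phi)}\text{ is not contained in the region of }\Phi.\tag3$$
For a festoon this is (1). For a bundle, $y(\Phi)$ would otherwise be a petal link of the same flower sharing a petal with $\Phi$, and so would belong to $\Phi$.

For each surviving index $i$, fix a link $y(i)\in\sigma(i)$ that covers $C_{h_i}$.

Suppose $y=y(\Phi)$ or $y=y(i)$ lies in a bundle $K$, and let $X$ be $S(\Phi)$ or $C_{h_i}$ respectively. The set $X$ meets $S_y$, does not contain it, and is not a compound set of the flower of $K$. By (F2), $X$ lies in one petal $P$, which $y$ touches.

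If a surviving route $i$ enters $K$ through this link, then $h_i\in P$. This is clear if $h_i\in X$. Otherwise $C_{h_i}$ overlaps $X$, and so it lies in $P$ by (F2). Thus $r(P)\le i$. When $r(P)=i$, designate $\varphi(P)=y$.

Order the petals of $K$ by rank. Give each designated petal $P\ne P_0$ the weight $w_{r(P)}$, and give all other petals weight zero. An index contributes weight only at the last piece of its route, because $P\neq P_0$ implies $r(K)<r(P)$. If $y(K)$ is defined, take as anchor a petal of $K$ containing an end of $y(K)$. Otherwise choose any anchor.

Apply Lemmas 10 and 11 to every bundle, and discard the indices for which (b) fails. This loses at most another $1/q$ fraction of the weight. There are now at most $5|L|$ links, of total cost at most $(1+7/q)\mathrm{OPT}$.

Regard a festoon as its own main part, and define spans and ranks of parts as for pieces. Whenever $y(\Phi)$ is defined, join the main part of $\Phi$ to the part containing $y(\Phi)$. The span of the latter part contains $S(\Phi)$, so ranks again never increase upwards.

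Each resulting tree of parts comes from one cluster. It contains at most one part of each piece, since a non-main part is a root and all parts below it come from proper descendants.

Turn each tree of parts into a move as follows.

- In the root part, let $\ell_0$ be a link whose span has minimum rank.
- Every other part is the main part of some $\Phi$. It has a link $x\to y(\Phi)$; for a bundle, take a link touching the anchor. Put $s(x)=y(\Phi)$.
- Within each part, use strong connectivity to choose supports forming a tree directed towards $x$ or $\ell_0$.
- Add each surviving index $i$ to the tree containing $y(i)$, with $s(i)=y(i)$.

We must check that $r(S_{\ell_0})<i$. A nonfinal bundle on route $i$ has rank $i$, so the route enters it through $\varphi(P_0)$, which lies in its main part. The tree of parts therefore follows the whole route.

The last part reached has rank less than $i$. For a festoon this is the definition of the route. For a bundle entered at petal $P$, either $r(P)<i$ already, or Lemma 11(b) applies. So the root part also has rank less than $i$.

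Omit moves without indices. The cost, weight and size bounds of Theorem 9 now hold.

### 6.4 The moves are thin

Extend the regions, which include $\Omega$, to a binary hierarchy of intervals from $\Omega$ down to singletons. Fix a move and an interval $U$ of the hierarchy. Let $U_1,U_2$ be its left and right children, if it has any. Let $Y$ be the smallest region containing $U$.

Call a part of the move *near* if its piece covers $Y$ or has region $Y$. **The number of near parts is bounded in terms of $q$.** Lemma 12 bounds all of them except the bundle parts with flower $Y$. Each of those, apart from the root part, has a link $y(K)$ in the move, which covers $Y$ by (3). A link serves at most two such bundles, since their spans are disjoint. Finally, at most $(4q+1)b$ real links of the move cover $Y$. Here a festoon contributes at most four, because each relevant span contains the first or last element of $Y$.

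We will use the following criterion.

**(N)** A part is near if its piece has region containing $U$, and $Y$ contains an end or the span of one of the part's links.

Indeed, that region contains $Y$. If it is not $Y$, the piece's span is not contained in $Y$, and (H1) applies. If the link in question is virtual, then $Y$ contains a marker, hence its whole petal, and hence an end of a real link of the piece.

Call a link *local* if its part is near and one of the following holds:

- it is a petal link;
- its span contains the first or last element of $U$, or the last element of $U_1$.

An element lies in at most two spans of a festoon. So there are at most $\lambda=\lambda(q)$ local links.

Let $W_U$ consist of the move's links with span inside $U$ and its indices with head in $U$. Say that a link *straddles* $U$ if its span meets $U$ but is not contained in it. By laminarity, the region of its piece then contains $U$.

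Suppose exactly one of $x$ and $y=s(x)$ lies in $W_U$. There are four cases.

1. **$x$ is a link in $W_U$.** Then $y$ has an end in $U$, and it straddles $U$ by (F3). By (N), $y$ is local.

2. **$x$ is a link outside $W_U$.** Its span meets $S_y\subseteq U$, so $x$ straddles $U$. The region of its piece therefore contains $S_y$. By (3), $x$ and $y$ lie in the same part. By (N), $x$ is local.

3. **$x=i$ is an index in $W_U$.** Then $y$ has an end in $C_{h_i}\subseteq Y$. If $S_y$ meets $U$, then $y$ straddles $U$ and is local. Otherwise $h_i\notin S_y$, so $S_y$ overlaps $C_{h_i}$. By (F4), $h_i$ is the first or last element of $U$.

4. **$x=i$ is an index outside $W_U$.** Then $h_i\notin S_y$ and $S_y\subseteq U$. Again $S_y$ overlaps $C_{h_i}$, so by (F4) $h_i$ is one of the two elements adjacent to $U$.

Every node has at most one support, and the heads are distinct. Hence $|\partial W_U|\le2\lambda+4$.

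Every link of $W_U\setminus(W_{U_1}\cup W_{U_2})$ is local. Its span meets both children, so its region contains $U$ and (N) applies. Likewise, if $U$ is a singleton, $W_U$ consists of local links and at most one index.

We can therefore split $W_U$ by removing at most $\lambda$ links one at a time, and then separating $W_{U_1}$ from $W_{U_2}$, ignoring empty sets. Removing a node increases $|\partial W|$ by at most two. Starting from $W_\Omega$, this shows that the move is $(4\lambda+4)$-thin. Theorem 9, and with it Theorem 1, follows. ∎

## 7. Limitations

The running times are polynomials of very large degree. Both guarantees are relative to the integral optimum, so they do not bound an integrality gap. We leave open whether $k$-VCA has a ratio below 2 for fixed $k\ge3$.
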